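\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Curl}{Curl}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ass}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\mathcal{L}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dg}{\bar\nabla}
\newcommand{\css}{\subset\subset}
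\newcommand{\res}{\,\llcorner\,}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\begin{Large}
On the passage from atomistic systems\\ to Griffith's theory of brittle fracture
\end{Large}
\\[0.5cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that frame indifferent lattice energies in any dimension $d\ge2$ $\Gamma$-converge to Griffith's functional of linearized brittle fracture in the regime where elastic and fracture energies are comparable. The interactions are general bounded multi-body potentials of finite range, and no regularizing term is added. The elastic part of the limit is given by the Cauchy-Born rule. The surface part is given by cell problems which allow the crack faces to relax. We also obtain compactness up to piecewise rigid motions and convergence of minimizers under boundary conditions. The main tools are a geometric rigidity estimate for lattices with broken cells and a descent through length scales which shows that narrow cracks cost as much as wide ones.
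\end{abstract}

\section{Introduction}

The purpose of this paper is to derive Griffith's energy from frame indifferent atomistic models in three dimensions, and in fact in every dimension. In the variational form of Griffith's theory \cite{FM}, a body stores linearly elastic energy in its bulk and a surface energy on its cracks. In a crystal both terms should come from a single interaction potential. If $\e$ is the lattice spacing, they are of the same order for displacements of size $\sqrt\e$. The continuum limit must therefore be taken together with a geometric linearization, although nothing is known about the cracks except a bound on their area.

Without fracture the situation is well understood. Alicandro and Cicalese \cite{AC} obtained nonlinear elasticity from pair potentials, and Schmidt \cite{S} obtained linear elasticity from multi-body potentials. Our starting point is the work of Braun and Schmidt \cite{BS} on multi-body potentials with $p$-growth. Such energies cannot be reduced to one-dimensional slices. Their idea is to use instead a piecewise affine interpolation which is controlled, cell by cell, by the full discrete gradient, and to identify the limiting density through cell problems on larger and larger cubes. We apply this idea to bounded potentials, for which cells can break.

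For fracture much less is known. Chains of atoms were treated by Braides, Lew and Ortiz \cite{BLO}, and geometrically linear pair interactions by Alicandro, Focardi and Gelli \cite{AFG}. With frame indifference, Friedrich and Schmidt derived a Griffith functional for a planar mass-spring system \cite{FS2}. In higher dimensions they computed the limiting minimal energy under uniaxial tension \cite{FS1}. For continuum models, Friedrich \cite{F1} justified the linearization in the plane, using the planar rigidity theorem of \cite{FS3}. The linearization results we know in dimension three rely on an additional regularization, either a second gradient \cite{F2} or a curvature term on the free surfaces \cite{FKZ}. To our knowledge the $\Gamma$-limit of the unregularized atomistic energy was open for $d\ge3$, and for potentials that allow surface relaxation it was open also for $d=2$.

To state our results, let $\la=A\Z^d$, $d\ge2$, be a Bravais lattice and let $\Lambda\subset\la$ be a finite set containing $A\{0,1\}^d$. For $y\colon\e\la\to\R^d$ and $U\subset\R^d$ put
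\[
\dg y(x)=\Big(\frac{y(x+\e z)-y(x)}{\e}\Big)_{z\in\Lambda},\qquad
E_\e(y,U)=\e^{d-1}\sum_{x\in\e\la\cap U}W(\dg y(x)).
\]
We write $Z=(z)_{z\in\Lambda}$ for the discrete gradient of the identity and set $r_0=2\diam\Lambda$. The energy of a crystal occupying a bounded Lipschitz domain $\Omega$ is
\[
F_\e(y)=E_\e\big(y,\{x\in\Omega:\dist(x,\partial\Omega)>r_0\e\}\big).
\]
Assumptions \ref{ass:inv}, \ref{ass:well} and \ref{ass:diss} on the cell energy $W$ are given in Section \ref{sec:prelim}. They say that $W$ is bounded and frame indifferent, that it has a single nondegenerate well, and that distant groups of atoms do not interact. The limiting functional is
\[
F(u)=\begin{cases}\displaystyle\int_\Omega Q(e(u))\,dx+\int_{J_u}\varphi(\nu_u)\,d\Hd&\text{if }u\in GSBD^2(\Omega),\\ \infty&\text{otherwise.}\end{cases}
\]
Here $GSBD^2$ is the space introduced in \cite{DM}, $e(u)$ is the symmetrized gradient, $J_u$ is the jump set with normal $\nu_u$, and
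\begin{equation}\label{eq:dens}
Q(M)=\frac{D^2W(Z)[MZ,MZ]}{2|\det A|},\qquad \varphi(\nu)=\lim_{N\to\infty}\frac{m_N(\nu)}{N^{d-1}}.
\end{equation}
The number $m_N(\nu)$, defined in \eqref{eq:cell}, is the least energy needed to separate a cube of side $N$ into two non-interacting parts across a plane with normal $\nu$. Both the shape of the cut and the positions of the atoms are optimized.

\begin{thm}[$\Gamma$-convergence]\label{thm:gamma}
Let Assumptions \ref{ass:inv}--\ref{ass:diss} hold. Then the limit in \eqref{eq:dens} exists and extends to a norm on $\R^d$. As $\e\to0$, the functionals $u\mapsto F_\e(\id+\sqrt\e\,u)$ $\Gamma$-converge to $F$ with respect to convergence in measure on $\Omega$.
\end{thm}

A crystal may break into fragments which move independently. Compactness therefore holds only after each fragment has been moved back.

\begin{thm}[Compactness]\label{thm:comp}
Let Assumptions \ref{ass:inv}--\ref{ass:diss} hold, let $\e_k\to0$ and $\sup_kF_{\e_k}(y_k)<\infty$. Along a subsequence there are a Caccioppoli partition $(P_j)$ of $\Omega$, rigid motions $T_j^k$ and $u\in GSBD^2(\Omega)$ such that
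\begin{gather}
\frac{(T_j^k)^{-1}y_k-\id}{\sqrt{\e_k}}\to u\quad\text{in measure on each }P_j,\label{eq:conv}\\
\e_k^{-1/2}\sup_\Omega|T_i^k-T_j^k|\to\infty\quad\text{for }i\ne j.\label{eq:div}
\end{gather}
Moreover, with $I=\Omega\cap\bigcup_{i\neq j}(\partial^*P_i\cap\partial^*P_j)$,
\begin{equation}\label{eq:liminf}
\liminf_{k\to\infty}F_{\e_k}(y_k)\ge\int_\Omega Q(e(u))\,dx+\int_{J_u\cup I}\varphi(\nu)\,d\Hd .
\end{equation}
\end{thm}

\begin{cor}[Convergence of almost minimizers]\label{cor:min}
Let Assumptions \ref{ass:inv}--\ref{ass:diss} hold, let $\Omega_0\css\Omega$ be open and convex, and let $g\in C^2(\R^d;\R^d)$. Then
\[
\lim_{\e\to0}\inf\{F_\e(y):y=\id+\sqrt\e g\text{ on }\e\la\setminus\Omega_0\}=\min\{F(u):u=g\text{ a.e.\ on }\Omega\setminus\Omega_0\}.
\]
For almost minimizers one can take $T_j^k=\id$ in Theorem \ref{thm:comp} on the fragment containing $\Omega\setminus\Omega_0$, and then $u$ solves the limiting problem.
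\end{cor}

There are two main difficulties. The first is rigidity. The estimate of Friesecke, James and M\"uller \cite{FJM} does not apply to cracked bodies. For $d\ge3$ a crack set of small area can meet every large sphere, so it cannot be enclosed and filled in as in the plane. Theorem \ref{thm:rig} gives the estimate, with the optimal scaling, outside a set whose perimeter is controlled by the energy. It is a nonlinear lattice counterpart of the Korn inequality of Cagnetti, Chambolle and Scardia \cite{CCS}. To prove it we push the interpolated displacement $y-\id$ forward under the midpoint map $\frac12(\id+y)$, counting preimages with signs. This turns the nonlinear strain into a linear one, and the Korn-Poincar\'e inequality of \cite{CCF} becomes available. The algebraic fact behind this step is classical in the theory of surfaces and frameworks: the difference of two isometric placements is an infinitesimal flex of their mean, see, e.g., \cite{P}. Degree arguments were used for multiwell rigidity in \cite{CS,JL}, and our patching of local rigid motions is in the spirit of \cite{CCI}.

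The second difficulty is the surface energy. Cracks open by an amount of order $\sqrt\e$, which is small compared with the body. One has to exclude that a thin layer of rotating fragments produces such an opening more cheaply than a complete cut. A related difficulty arises in geometrically linear homogenization, where it is handled in the plane by a piecewise Korn inequality \cite{FPS}. We argue differently. A sequence which undercuts the cell formula as much as possible must look like one flat crack in a nested family of ever smaller boxes. In a box of size $\sqrt\e$ this crack is wide open, and there the cell formula applies.

Our assumptions have two limitations. The potentials are bounded, so Morse potentials are allowed, but the core of a Lennard-Jones potential has to be truncated. Also, only atoms that are close in the reference lattice interact, so interpenetration of fragments is not prevented.

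Section \ref{sec:prelim} contains the assumptions and the results we quote. Rigidity and compactness are proved in Section \ref{sec:rig}. Section \ref{sec:surf} deals with the surface energy, and Section \ref{sec:main} completes the proofs of the statements above.

\section{The model and general preliminaries}\label{sec:prelim}

\subsection{The atomistic model}

A rigid motion is a map $Tx=Rx+b$ with $R\in SO(d)$. It acts on $(\R^d)^\Lambda$ entry by entry, and $\mathcal R$ denotes the orbit of $Z$. An infinitesimal rigid motion is a map $x\mapsto Mx+b$ with $M^T=-M$.

\begin{ass}\label{ass:inv}
$W\colon(\R^d)^\Lambda\to[0,\infty)$ is continuous, bounded and invariant under rigid motions.
\end{ass}

\begin{ass}\label{ass:well}
$W(Z)=0$, $W$ is $C^2$ near $Z$, and $W(Y)\ge c_0\min\{\dist^2(Y,\mathcal R),1\}$ for some $c_0>0$.
\end{ass}

\begin{ass}\label{ass:diss}
For each $\emptyset\ne S\subsetneq\Lambda$ there is a continuous function $W_S$ on $(\R^d)^\Lambda$ which is unchanged when one rigid motion is applied to $(Y_z)_{z\in S}$ and another to $(Y_z)_{z\notin S}$, and which satisfies
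\[
\lim_{t\to\infty}\sup\big\{|W(Y)-W_S(Y)|:|Y_z-Y_{z'}|\ge t\text{ for all }z\in S,\ z'\notin S\big\}=0.
\]
\end{ass}

We set $W_\emptyset=W_\Lambda=W$. The assumptions imply $W\le C\dist^2(\cdot,\mathcal R)$ and $W_S=W_{\Lambda\setminus S}$, as well as $c_0\le W_S\le\sup W$ for $\emptyset\ne S\subsetneq\Lambda$. The form $D^2W(Z)$ is positive semidefinite, and $Q(M)=Q(\sym M)\ge c|\sym M|^2$.

A basic example is $W(Y)=\sum_{\{z,z'\}}V_{zz'}(|Y_z-Y_{z'}|)+\vartheta(Y)$. Here $V_{zz'}\geq0$ is a Morse potential vanishing at $|z-z'|$. The function $\vartheta\ge0$ is continuous and invariant, is positive at the mirror images of $Z$, and vanishes near $\mathcal R$ and for $Y$ of large diameter. Nonnegative bond-angle terms with a cut-off which vanish at $Z$ may be added. In general $W_S$ need not be minimal at $Z$, so that free surfaces can relax.

Deformations are defined on the whole lattice, by arbitrary extension if necessary. In statements on convergence they are taken to be constant on the sets $x+\e A[0,1)^d$, and in Theorem \ref{thm:gamma} the energy is $\infty$ for all other functions. We refer to the term of $E_\e$ indexed by $x$ as the cell $x$, with atoms $x+\e\Lambda$. We allow translated lattices throughout. This permits us to \emph{zoom}: the map $y'(x)=y(x_0+rx)/r$ is a deformation of a lattice of spacing $\e/r$, and
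\begin{equation}\label{eq:zoom}
E_{\e/r}(y',U)=r^{1-d}E_\e(y,x_0+rU).
\end{equation}

We will often use an elementary fact. If $U$ is bounded, $a$ is affine and $|a|\le t$ on a subset of $U$ of measure $\gamma>0$, then
\begin{equation}\label{eq:aff}
\sup_U|a|+|\nabla a|\le C(U)\,t/\gamma .
\end{equation}
Indeed, that subset lies in a slab of width at most $Ct/|\nabla a|$.

\subsection{Results from the continuum theory}

For sets of finite perimeter and Caccioppoli partitions see \cite{AFP}. Let $U$ be a bounded connected Lipschitz domain. We use the following results.

\begin{enumerate}[(A)]
\item \cite{FJM} For $v\in H^1(U;\R^d)$ there is $R\in SO(d)$ with $\|\nabla v-R\|_{L^2}\le C\|\dist(\nabla v,SO(d))\|_{L^2}$. The constant is invariant under dilations of $U$.

\item \cite{CG} Let $p=d/(d-1)$. If $\beta\in L^1(U;\R^{d\times d})$ and $\Curl\beta$ is a finite measure, there is $R\in SO(d)$ with $\|\beta-R\|_{L^p}\le C\|\dist(\beta,SO(d))\|_{L^p}+C|\Curl\beta|(U)$.

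\item \cite{CCF} If $U$ is a cube and $f\in SBD(U)$, there are an infinitesimal rigid motion $a$ and a set $\omega$ with $|\omega|\le C\Hd(J_f)$ and $\int_{U\setminus\omega}|f-a|\le C\int_U|e(f)|$.

\item \cite{CC2} If $u_n\in GSBD^2(U)$, $u_n\to u$ in measure and $\int_U|e(u_n)|^2+\Hd(J_{u_n})\le C$, then $u\in GSBD^2(U)$ and $e(u_n)\rightharpoonup e(u)$ in $L^2$.

\item (\cite{CC1} followed by \cite{CT}.) Let $u\in GSBD^2(U)$ and let $\varphi$ be a norm. There are sets $\Sigma_n$, each the intersection of $U$ with a finite union of $(d-1)$-simplices, and $w_n\in W^{2,\infty}(U\setminus\Sigma_n;\R^d)$ with $J_{w_n}=\Sigma_n$ up to $\Hd$-null sets, such that $w_n\to u$ in measure, $e(w_n)\to e(u)$ in $L^2$ and $\limsup_n\int_{\Sigma_n}\varphi(\nu)\le\int_{J_u}\varphi(\nu_u)$. Given an open $V\css U$ with $\Hd(J_u\cap\overline V)=0$, one may also require $\Hd(\Sigma_n\cap\overline V)\to0$.
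\end{enumerate}

\section{A general rigidity result}\label{sec:rig}

\subsection{Statement of the rigidity result}

The following theorem uses only the lower bound in Assumption \ref{ass:well}.

\begin{thm}[Rigidity with broken cells]\label{thm:rig}
Let $U\subset\R^d$ be open and let $U'\css U$ be open and connected. There are $\eta,C>0$ with the following property. If $\e\le\eta$ and $E:=E_\e(y,U)\le\eta$, then there are a rigid motion $Tx=Rx+b$, a deformation $v$ and finitely many balls with radii $r_i\ge\e$ such that $v=y$ outside these balls and
\begin{equation}\label{eq:rig}
\sum_ir_i^{d-1}\le CE,\qquad \e^d\sum_{x\in\e\la\cap U'}\big(|v(x)-Tx|^2+|\dg v(x)-RZ|^2\big)\le C\e E .
\end{equation}
\end{thm}

\subsection{Interpolation}

Let $\e=1$. We divide each parallelepiped $x+A[0,1]^d$ into the $d!$ simplices of the Kuhn triangulation and let $\tilde y$ be the continuous piecewise affine interpolation of $y$. The cell $x$ is called \emph{intact} if $W(\dg y(x))<c_0$ and \emph{broken} otherwise. Let $G$ be the union of the parallelepipeds of the intact cells. For an intact cell $x$, Assumption \ref{ass:well} gives a rigid motion $T_x$ with
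\begin{equation}\label{eq:intact}
|\tilde y-T_x|+|\nabla\tilde y-\nabla T_x|\le C\,W(\dg y(x))^{1/2}\quad\text{on }x+A[0,1]^d .
\end{equation}
In particular $|\nabla\tilde y|\le C$ on $G$. A set $U$ contains at most $E_1(y,U)/c_0$ broken cells.

\subsection{A preliminary lemma}

We first prove an estimate on most of a ball. Put $K=3\sqrt d+1$.

\begin{lem}\label{lem:weak}
For every $\theta>0$ there are $\eta_\theta,C_\theta>0$ with the following property. If $r\ge r_0$ and $E:=E_1(y,B_{Kr}(x_0))\le\eta_\theta r^{d-1}$, then for some rigid motion $T$
\[
\Big|B_r(x_0)\setminus\big\{x\in G:|\tilde y(x)-Tx|\le C_\theta\,r\,(r^{-d}E)^{1/2}\big\}\Big|\le\theta r^d .
\]
\end{lem}

\begin{proof}
Zoom so that $B_r(x_0)$ becomes the unit ball, and let $D_s=(-s,s)^d$. In this proof $o(1)$ denotes quantities which tend to zero with $\eta_\theta$, uniformly in $r$ and $y$. By \eqref{eq:intact},
\begin{gather*}
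\Hd(\partial G\cap D_3)+|D_3\setminus G|=o(1),\\
\sigma:=\|\dist(\nabla\tilde y,SO(d))\|_{L^2(G\cap D_3)}\le C(r^{-d}E)^{1/2}=o(1).
\end{gather*}

\emph{Step 1. A rough estimate.} The field $\beta=1_G\nabla\tilde y$ satisfies $|\Curl\beta|(D_3)\le C\Hd(\partial G\cap D_3)$. By (B) there is a rotation $R$ with $\|\beta-R\|_{L^1(D_3)}=o(1)$. Let $f=1_G(\tilde y-R\,\id)$. Joining pairs of points by paths parallel to the axes, we find
\[
\int_{D_3}\int_{D_3}\min\{|f(x)-f(x')|,1\}\,dx\,dx'\le C\int_{D_3}|\nabla f|+C\Hd(\partial G\cap D_3)=o(1).
\]
Hence, after composing $y$ with a rigid motion, $w=\tilde y-\id$ satisfies
\begin{equation}\label{eq:rough}
\int_{G\cap D_3}\big(|\nabla w|+\min\{|w|,1\}\big)\,dx=o(1).
\end{equation}
By Fubini's theorem there is $s\in(2,3)$ with $\Hd(\{x\in G\cap\partial D_s:|w|\ge1\})=o(1)$.

\emph{Step 2. The midpoint map.} Put $G'=G\cap D_s$, $D=D_{3/2}$ and $m=\id+\frac12w$. We may assume that $\det\nabla m\ne0$ on every simplex. Otherwise we perturb the nodal values, keeping $G$ fixed, and pass to the limit in the final estimate. For a continuous function $h$ which is affine on each simplex define, for a.e.\ $z\in D$,
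\[
h_*(z)=\sum_{x\in G',\ m(x)=z}\sgn(\det\nabla m(x))\,h(x).
\]
This function is piecewise affine on a finite polyhedral partition of $D$. Consider two simplices of $G$ with a common face. Their images either lie on opposite sides of the image of the face and carry the same sign, or lie on the same side and carry opposite signs. In both cases the face contributes no jump to $h_*$. Thus $h_*$ jumps only on $m(\partial G')$. A point $x\in\partial D_s$ with $m(x)\in D$ satisfies $|w(x)|\ge1$, and $\nabla m$ is bounded on $G$. Therefore
\begin{equation}\label{eq:jump}
\Hd(J_{w_*}\cap D)+|D1_*|(D)=o(1),
\end{equation}
where $D1_*$ is the distributional derivative of the degree $1_*$.

Let $n(z)$ be the number of preimages of $z$ in $G'$. By \eqref{eq:rough}, the set $G'\cap m^{-1}(D)$ differs from $D$ by measure $o(1)$, and $\int_{G'}|\det\nabla m-1|=o(1)$. The area formula shows that $\int_Dn$ and $\int_D1_*$ both equal $|D|+o(1)$. By \eqref{eq:jump} and Poincar\'e's inequality, $\int_D|1_*-1|=o(1)$. Since $n\ge1_*$, we obtain
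\begin{equation}\label{eq:one}
\int_D\big(|n-1|+|1_*-1|\big)\,dz=o(1).
\end{equation}

\emph{Step 3. The strain becomes linear.} If $R\in SO(d)$ and $R+\Id$ is invertible, then $(R-\Id)(R+\Id)^{-1}$ is skew. Such rotations are dense in $SO(d)$. Hence the polynomial $M\mapsto\sym\big((M-\Id)\adj(M+\Id)\big)$ vanishes on $SO(d)$, and on bounded sets it is bounded by $C\dist(M,SO(d))$. On the image of a simplex, the gradient of $w\circ m^{-1}$ is $\nabla w(\nabla m)^{-1}$. Changing variables on each simplex gives
\[
\int_D|e(w_*)|\,dz\le\int_{G'}\big|\sym(\nabla w\,\adj\nabla m)\big|\,dx\le C\sigma .
\]
Now apply (C) to $w_*$. By \eqref{eq:jump}, \eqref{eq:one} and Chebyshev's inequality, there are a skew matrix $M$, a vector $b$ and a set $Y\subset D$ with $|Y|\le\theta/2+o(1)$ such that
\[
n=1_*=1\quad\text{and}\quad|w_*(z)-Mz-b|\le C\sigma/\theta\qquad\text{on }D\setminus Y.
\]
Moreover $|G'\cap m^{-1}(Y)|\le\int_Yn+o(1)\le\theta/2+o(1)$. For all $x\in D_1$ outside a set of measure $\theta/2+o(1)$ we thus have $x\in G$, $m(x)\in D\setminus Y$ and $w_*(m(x))=w(x)$. At these points
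\[
\big|(\Id-\tfrac12M)\tilde y(x)-(\Id+\tfrac12M)x-b\big|\le C\sigma/\theta .
\]
The matrix $(\Id-\frac12M)^{-1}$ has operator norm at most one, and $(\Id-\frac12M)^{-1}(\Id+\frac12M)$ is a rotation. This proves the lemma.
\end{proof}

\subsection{Proof of the rigidity result}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
Choose a connected Lipschitz domain $U''$ with $U'\css U''\css U$. We dilate by $1/\e$ and keep the names of the sets, so that now $E=E_1(y,U)\le\eta\e^{1-d}$. Fix a small $\theta$, depending only on $A$ and $\Lambda$, and put $\eta_1=K^{1-d}\eta_\theta$.

\emph{Step 1. A covering.} Call a ball $B_s(x)\subset U$ heavy if $s\ge r_0$ and $E_1(y,B_s(x))>\eta_1s^{d-1}$. Vitali's selection gives finitely many disjoint heavy balls $B_{s_i}(x_i)$ such that every heavy ball of radius $s$ meets one with $s_i\ge s/2$. Clearly $\sum_is_i^{d-1}\le E/\eta_1$. With $\ell=1/(100K)$ define the $\ell$-Lipschitz function
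\[
\rho(x)=\max\big\{r_0,\ \max_i\,(s_i-\ell|x-x_i|)\big\}.
\]
If $B_s(x)$ is heavy, then $|x-x_i|\le3s_i$ for some $i$ with $s_i\ge s/2$, so $\rho(x)\ge s/4$. For $x\in U''$ and small $\eta$, the ball $B_{10K\rho(x)}(x)$ lies in $U$, and it is therefore not heavy.

Take a maximal family of points $p_a\in U''$ for which the balls $B_{\rho_a/5}(p_a)$, $\rho_a=\rho(p_a)$, are disjoint. Since $\rho$ is $\ell$-Lipschitz, the balls $B_{\rho_a}(p_a)$ cover $U''$ and the balls $B_{10K\rho_a}(p_a)$ have bounded overlap. Write $B_a=B_{2\rho_a}(p_a)$, and $b\sim a$ if $B_a\cap B_b\ne\emptyset$. In that case $\frac12\le\rho_a/\rho_b\le2$. Let $(\phi_a)$ be a partition of unity on $U''$ with $\phi_a$ supported in $B_a$ and $|\nabla\phi_a|\le C/\rho_a$.

\emph{Step 2. Patching.} Lemma \ref{lem:weak} on $B_{10\rho_a}(p_a)$ gives a rigid motion $T_a$ with gradient $R_a$. Put
\[
E_a=E_1(y,B_{10K\rho_a}(p_a)),\qquad\delta_a=\sum_{b\sim a}(\rho_b^{-d}E_b)^{1/2},\qquad\text{so that}\quad\sum_a\rho_a^d\delta_a^2\le CE .
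\]
If $b\sim a$ and $\theta$ is small, the estimates of the lemma for $T_a$ and $T_b$ hold simultaneously on half of $B_{\rho_b}(p_b)$. By \eqref{eq:aff}, $\rho_a^{-1}|T_a-T_b|+|R_a-R_b|\le C\delta_a$ on $B_a$. Hence $v^0=\sum_a\phi_aT_a$ satisfies $|\nabla v^0-R_a|\le C\delta_a$ on $B_a\cap U''$. By (A) and Poincar\'e's inequality there is a rigid motion $Tx=Rx+b$ with
\[
\int_{U''}\big(\e^2|v^0-T|^2+|\nabla v^0-R|^2\big)\,dx\le CE .
\]
For $x\in\la\cap U'\cap B_{\rho_a}(p_a)$, the convex hull of $x+\Lambda$ lies in $B_a\cap U''$, so $\nabla v^0$ oscillates there by at most $C\delta_a$. Each $a$ occurs for at most $C\rho_a^d$ such points. We may thus pass from the integral to the sum:
\begin{equation}\label{eq:v0}
\sum_{x\in\la\cap U'}\big(\e^2|v^0-T|^2+|\dg v^0-RZ|^2\big)\le CE .
\end{equation}

\emph{Step 3. Restoring $y$.} Let $\rho_a=r_0$ and $x\in\la\cap B_a$. For small $\theta$ the exceptional set of Lemma \ref{lem:weak} fills less than half of $x+A[0,1]^d$. So the cell $x$ is intact, and \eqref{eq:intact} and \eqref{eq:aff} give $|y(x)-T_ax|\le CE_a^{1/2}$. Define $v=y$ outside $U''$ and
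\[
v=v^0+\sum_{a:\,\rho_a=r_0}\phi_a\,(y-T_a)\quad\text{on }\la\cap U''.
\]
Then $\sum_{\la\cap U''}|v-v^0|^2\le CE$, so \eqref{eq:v0} also holds for $v$. Finally, $v(x)\ne y(x)$ is possible only if $x\in B_a$ for some $a$ with $\rho_a>r_0$. Then $\rho_a=s_i-\ell|p_a-x_i|$ for some $i$, and $x$ lies in the ball of radius $r_i=(2+1/\ell)s_i$ about $x_i$. Scaling back gives \eqref{eq:rig}.
\end{proof}

\subsection{Sequences with bounded energy}

\begin{prop}\label{prop:comp}
Let $\Omega$ be any bounded Lipschitz domain and $\e_k\to0$. Suppose that the measures $E_{\e_k}(y_k,\cdot)$ converge locally weakly* in $\Omega$ to a finite measure $\mu$. Along a subsequence there are a Caccioppoli partition $(P_j)$, rigid motions $T_j^k$ and $u\in GSBD^2(\Omega)$ satisfying \eqref{eq:conv} and \eqref{eq:div}. Moreover $\mu\ge Q(e(u))\,dx$.
\end{prop}

\begin{proof}
\emph{Step 1. The fragments.} Let $\eta$ be the constant of Theorem \ref{thm:rig} for $B_1\css B_2$. Call a ball $B$ with rational centre and rational radius $h$ good if $\overline{2B}\subset\Omega$ and $\mu(\overline{2B})<\eta h^{d-1}$, where $2B$ is the concentric double. For large $k$, Theorem \ref{thm:rig} and \eqref{eq:zoom} give $T_k^B$, $v_k^B$ and a union of balls $\omega_k^B$. We enlarge these balls by a fixed factor, so that $y_k=v_k^B$ on all atoms of every cell whose parallelepiped is not contained in $\omega^B_k$.

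By a diagonal argument, for every good ball we have $\omega_k^B\to\omega^B$ in $L^1$ and
\[
u_k^B:=\frac{(T_k^B)^{-1}v_k^B-\id}{\sqrt{\e_k}}\to u^B,\qquad\dg u_k^B\rightharpoonup(\nabla u^B)Z\qquad\text{in }L^2_{loc}(B).
\]
The weak limit is identified by summation by parts. Here $u^B\in H^1(B;\R^d)$ and
\begin{equation}\label{eq:ball}
\int_B|\nabla u^B|^2+\Per(\omega^B)+h^{-1}|\omega^B|\le C\mu(\overline{2B}).
\end{equation}
We may also assume that for any two good balls either $\e_k^{-1/2}\sup_\Omega|T_k^B-T_k^{B'}|\to\infty$, or $\e_k^{-1/2}((T_k^{B'})^{-1}T_k^B-\id)$ converges to an infinitesimal rigid motion. The second alternative is an equivalence relation. For each class $j$, let $T_j^k$ be the rigid motions of one of its balls, and let $P_j$ be the union of the sets $B\setminus\omega^B$ over the class. By \eqref{eq:aff} the $P_j$ are disjoint up to null sets, and \eqref{eq:div} holds. Also \eqref{eq:conv} holds, with a limit $u$ that differs from $u^B$ on $B\setminus\omega^B$ by an infinitesimal rigid motion.

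\emph{Step 2. Regularity of the limit.} For small rational $h$ consider the balls of radius $h$ with centres in $\frac hd\Z^d$ that meet $\Omega$. At most $Ch^{1-d}$ of them are not good. Let $N_h$ be the union of these and of the sets $\omega^B$ of the good ones. By \eqref{eq:ball}, $\Per(N_h)\le C$ and $|N_h|\le Ch$. In particular the $P_j$ cover almost all of $\Omega$. In each good ball of this family the complement of $N_h$ lies in a single $P_j$. Hence $\sum_j\Per(P_j\setminus N_h;\Omega)\le\Per(N_h)$. Letting $h\to0$ shows that $(P_j)$ is a Caccioppoli partition.

Locally, $u^h=u1_{\Omega\setminus N_h}$ is an $H^1$ function multiplied by $1_{\Omega\setminus N_h}$. So $u^h\in GSBD^2(\Omega)$ with $\Hd(J_{u^h})\le C$, and $\int|e(u^h)|^2\le C$ by \eqref{eq:ball}. By (D), $u\in GSBD^2(\Omega)$ and $e(u)=e(u^B)$ a.e.\ on $B\setminus\omega^B$.

\emph{Step 3. The bulk energy.} Let $\chi_k$ be the indicator function of $\{x\in B\setminus\omega_k^B:|\dg u_k^B|\le\e_k^{-1/4}\}$. It converges in measure to $1_{B\setminus\omega^B}$, so $\chi_k\dg u_k^B\rightharpoonup1_{B\setminus\omega^B}(\nabla u^B)Z$. Where $\chi_k=1$, frame indifference and Taylor's formula give
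\[
W(\dg y_k)=W(Z+\sqrt{\e_k}\,\dg u_k^B)\ge\tfrac{\e_k}2D^2W(Z)[\dg u_k^B,\dg u_k^B]-o(\e_k)|\dg u_k^B|^2 .
\]
The quadratic form is convex. By weak lower semicontinuity, $\mu\ge Q(e(u))\,dx$ on $B\setminus\omega^B$. Countably many such sets cover almost all of $\Omega$.
\end{proof}

\section{The surface energy}\label{sec:surf}

\subsection{The cell problem}

A labelling $\chi\colon\e\la\to\{0,1\}$ divides the atoms into two groups, which we regard as infinitely far apart. Put $S(x)=\{z\in\Lambda:\chi(x+\e z)=1\}$ and
\[
E_\e(y,\chi,U)=\e^{d-1}\sum_{x\in\e\la\cap U}W_{S(x)}(\dg y(x)).
\]
A cell is \emph{mixed} if $\emptyset\neq S(x)\ne\Lambda$. For a unit vector $\nu$, let $\chi_\nu$ be the indicator function of $\{x\cdot\nu>0\}$, and let $C_\nu=C_{-\nu}$ be an open unit cube centred at $0$ with two faces orthogonal to $\nu$. For real $N>0$ set
\begin{equation}\label{eq:cell}
m_N(\nu)=\inf\big\{E_1(y,\chi,NC_\nu):(y,\chi)=(\id,\chi_\nu)\text{ where }\dist(\cdot,\R^d\setminus NC_\nu)\le r_0\big\}.
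\end{equation}

We will use the following \emph{tiling}. Let $(y^N,\chi^N)$ be admissible in \eqref{eq:cell} with energy at most $m_N(\nu)+1$. Let $\Sigma$ be a compact $(d-1)$-dimensional polytope in a hyperplane $H=\{x\cdot\nu=c\}$. Take a square grid of spacing $(N+C)\e$ in $H$, aligned with $C_\nu$. For each square contained in $\Sigma$, place a translate of $\e NC_\nu$ centred at a lattice point nearest to the centre of the square. These tiles are disjoint if $C$ is large. Define $(\hat y,\hat\chi)$ as the rescaled and translated copy of $(y^N,\chi^N)$ in each tile, and as $(\id,1_{\{x\cdot\nu>c\}})$ elsewhere. Apart from the copies, only cells within distance $C\e$ of $H$ which are outside the tiles or near their sides contribute energy. There are $O(N^{d-2})$ of them per tile, and $o(\e^{1-d})$ along the relative boundary of $\Sigma$. So for fixed $N$, the energy in the $CN\e$-neighbourhood of $\Sigma$ is at most
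\begin{equation}\label{eq:tile}
\big(N^{1-d}m_N(\nu)+C/N\big)\Hd(\Sigma)+o(1)\qquad\text{as }\e\to0 .
\end{equation}
Also $|\hat y-\id|\le C_N\e$.

\begin{lem}\label{lem:norm}
The limit $\varphi(\nu)$ in \eqref{eq:dens} exists, and its positively one-homogeneous extension is a norm.
\end{lem}

\begin{proof}
Tiling the central section of $C_\nu$, apart from an arbitrarily thin margin, gives competitors for $m_{1/\e}(\nu)$. By \eqref{eq:tile}, $\limsup_{L\to\infty}L^{1-d}m_L(\nu)\le N^{1-d}m_N(\nu)+C/N$ for all $N$. So the limit exists. Clearly $\varphi\le C$. Exchanging the labels, and correcting $O(N^{d-2})$ of them in the boundary layer, shows that $\varphi$ is even. Some column $a$ of $A$ has $|a\cdot\nu|\ge c$, and each lattice line parallel to $a$ through the middle part of the central section contains a mixed cell. Hence $\varphi\ge c>0$.

Let $P$ be a polyhedral set which agrees with $\{x\cdot\nu>0\}$ near $\partial C_\nu$. Tiling its faces gives
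\[
\varphi(\nu)\le\int_{\partial P\cap C_\nu}\varphi(\nu_P)\,d\Hd .
\]
Given $\nu=\nu_1+\nu_2$ with linearly independent $\nu_1,\nu_2$, choose for $\partial P$ a fine staircase whose faces are orthogonal to $\nu_1$ and $\nu_2$. It can be joined to the plane near $\partial C_\nu$ with arbitrarily small additional area. This standard choice yields $\varphi(\nu)\le\varphi(\nu_1)+\varphi(\nu_2)$.
\end{proof}

For the pair potentials in the example of Section \ref{sec:prelim}, counting label changes along lattice lines gives $\varphi(\nu)=|\det A|^{-1}\sum_{\{z,z'\}}V_{zz'}(\infty)\,|(z-z')\cdot\nu|$.

\subsection{Preliminary lemmata}

From now on $B$ is the open unit ball and $\alpha$ is the volume of the unit ball of $\R^{d-1}$.

\begin{defi}
A \emph{crack sequence} with normal $\nu$ consists of $\e_k\to0$, deformations $y_k$, rigid motions $T_k^\pm$ and numbers $\Delta_k>0$ such that
\[
\frac{\Delta_k}{\sqrt{\e_k}}\to\infty,\qquad|T_k^+-T_k^-|\ge\Delta_k\text{ on }B,\qquad\frac{y_k-T_k^\pm}{\Delta_k}\to0\text{ in measure on }B^\pm,
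\]
where $B^\pm=B\cap\{\pm x\cdot\nu>0\}$. Its \emph{cost} is $\alpha^{-1}\liminf_kE_{\e_k}(y_k,B)$.
\end{defi}

Our goal is to show that the cost is at least $\varphi(\nu)$. We begin with cracks that are wide compared with the ball.

\begin{lem}\label{lem:wide}
Consider a crack sequence with $\Delta_k\to\infty$. Suppose that $E_{\e_k}(y_k,\cdot)$ converges locally weakly* in $B$ to $\lambda\Hd\res\nu^\perp$ with a constant $\lambda$. Then $\lambda\ge\varphi(\nu)$.
\end{lem}

\begin{proof}
After a fixed zoom and a translation of size $O(\e_k)$, the hypotheses hold on $3C_\nu$ and $0$ is a lattice point. We omit the index $k$ and fix a small $\delta>0$.

\emph{Step 1. Rigid top and bottom.} The energy in a neighbourhood of $U^\pm=\{x\in2C_\nu:\delta<\pm x\cdot\nu<4\delta\}$ tends to zero. Theorem \ref{thm:rig} gives $v^\pm$, $\hat T^\pm$ and exceptional balls. By \eqref{eq:aff}, $\hat T^\pm-T^\pm=o(\Delta)$ on $3C_\nu$. Let $\zeta$ be a cut-off function with $\zeta=1$ on $[0,\frac52\delta]$ and $\zeta=0$ on $[3\delta,\infty)$. Define
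\[
y'=y\ \text{ if }|x\cdot\nu|\le2\delta,\qquad y'=\hat T^\pm+\zeta(|x\cdot\nu|)(v^\pm-\hat T^\pm)\ \text{ if }\pm x\cdot\nu>2\delta .
\]
The cells with all atoms in one of the outer regions have total energy $o(1)$, by \eqref{eq:rig} and $W\le C\dist^2(\cdot,\mathcal R)$. A cell that straddles a plane $x\cdot\nu=\pm2\delta$ is unchanged unless it has an atom in an exceptional ball. There are at most $C\sum_i(r_i/\e)^{d-1}=o(\e^{1-d})$ such cells. Hence $E_\e(y',C_\nu)\le\lambda+o(1)$.

\emph{Step 2. Labels.} The function $f=|y'-\hat T^-|$ vanishes for $x\cdot\nu\le-3\delta$ and is at least $\Delta/2$ for $x\cdot\nu\ge3\delta$. By averaging there is $t\in(\Delta/8,\Delta/4)$ such that at most $C\e^{1-d}\Delta^{-1/2}=o(\e^{1-d})$ atoms in $2C_\nu$ satisfy $|f-t|\le\e\sqrt\Delta$. Let $\chi=1_{\{f>t\}}$. In a mixed cell containing none of these atoms, the two groups are at distance at least $\e(2\sqrt\Delta-r_0)$ under $y'$. Such cells are broken, so there are $O(\e^{1-d})$ of them in $C_\nu$. Assumption \ref{ass:diss} now gives $E_\e(y',\chi,C_\nu)\le\lambda+o(1)$.

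Apply $(\hat T^-)^{-1}$ to the atoms with label $0$ and $(\hat T^+)^{-1}$ to those with label $1$. This does not change the energy, and the resulting pair equals $(\id,\chi_\nu)$ for $|x\cdot\nu|\ge3\delta$. Resetting it to $(\id,\chi_\nu)$ in the rest of the boundary layer, and outside $C_\nu$, costs at most $C\delta+o(1)$. We obtain a competitor for $m_{1/\e}(\nu)$. Thus $\varphi(\nu)\le\lambda+C\delta$, and we let $\delta\to0$.
\end{proof}

The next lemma is an application of the blow-up method of \cite{FoM}.

\begin{lem}\label{lem:blow}
Let $\psi$ be a norm such that, for all $\nu$, every crack sequence with normal $\nu$ has cost at least $\psi(\nu)$. Then in Proposition \ref{prop:comp} we have $\mu\ge\psi(\nu)\Hd\res(J_u\cup I)$, where $I$ is defined as in Theorem \ref{thm:comp}.
\end{lem}

\begin{proof}
The set $J_u\cup I$ is rectifiable and has finite measure. It therefore suffices to show that $\lim_{r\to0}\mu(\overline{B_r(x)})/(\alpha r^{d-1})\ge\psi(\nu(x))$ at $\Hd$-a.e.\ point $x$ of it.

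Let $x\in J_u\setminus I$. We may assume that $x$ is a point of density one of some $P_j$. Put
\[
T_k^\pm=T_j^k\circ(\id+\sqrt{\e_k}\,u^\pm(x)),\qquad\Delta_k=\sqrt{\e_k}\,|u^+(x)-u^-(x)| .
\]

Next consider $\partial^*P_i\cap\partial^*P_j$, with $\nu$ pointing into $P_i$, and let $d_k=\sup_\Omega|T_i^k-T_j^k|$. Along a subsequence $(T_i^k-T_j^k)/d_k$ converges to a nonzero affine map $a$. The two largest singular values of a difference of two rotations are equal, so $\nabla a$ does not have rank one. Hence $a(x)\ne0$ for $\Hd$-a.e.\ $x$. At such a point put $T_k^+=T_i^k$, $T_k^-=T_j^k$ and $\Delta_k=d_k|a(x)|/2$.

In both cases, zoom to $B_r(x)$. The ratio of the opening to the square root of the lattice spacing becomes $\Delta_k/\sqrt{r\e_k}$. It tends to infinity if first $k\to\infty$ and then $r\to0$. By \eqref{eq:conv} and the definitions of $u^\pm(x)$ and of the reduced boundary, a diagonal sequence is a crack sequence with normal $\nu(x)$. By \eqref{eq:zoom} it can be chosen with cost at most $\lim_{r\to0}\mu(\overline{B_r(x)})/(\alpha r^{d-1})$.
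\end{proof}

Finally we need that flat interfaces are isolated minimizers in a suitable box, with no conditions on its sides. Let $\psi=\kappa(\varphi+\tau|\cdot|)$ with $\kappa,\tau>0$, and let $n$ be a unit vector. Choose a subgradient $\xi$ of $\varphi$ at $n$ and put $b=\kappa(\xi+\tau n)/\psi(n)$. Then $b\cdot n=1$, and for unit vectors $\nu$
\begin{equation}\label{eq:cal}
\psi(\nu)\ge\psi(n)\,b\cdot\nu+\kappa\tau(1-n\cdot\nu).
\end{equation}
Let $q$ be an open unit cube in $n^\perp$ centred at $0$, and set
\[
\Pi=\{x'+tb:x'\in q,\ |t|<1\},\qquad\Pi^\pm=\Pi\cap\{\pm x\cdot n>0\}.
\]

\begin{lem}\label{lem:flat}
There is $\delta_0\in(0,\frac18)$ with the following property. If $P\subset\Pi$ has finite perimeter, $|P\triangle\Pi^-|\le\delta_0$ and $\int_{\Pi\cap\partial^*P}\psi(\nu_P)\,d\Hd\le\psi(n)$, then $P=\Pi\cap\{x\cdot n<h\}$ up to a null set, with $|h|\le\delta_0$.
\end{lem}

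\begin{proof}
Let $\nu_P$ be the outer normal and $c_1=\min_{|\nu|=1}\psi(\nu)$. Let $a_-(s)$ be the area of the section of $\Pi\setminus P$ at height $x\cdot n=s$, and let $p_-(s)$ be the perimeter of $P$ in $\Pi\cap\{x\cdot n<s\}$. We claim that $2\psi(n)a_-(s)\le c_1p_-(s)$ for a set of $s\in(-\frac34,-\frac12)$ of positive measure. Otherwise, by the relative isoperimetric inequality, $V(s)=\int_{-1}^sa_-$ satisfies $V'>cV^{(d-1)/d}$ a.e.\ in this interval. Then $V>0$ there, and integration gives $V(-\frac12)\ge(c/4d)^d$. This is impossible for small $\delta_0$.

In the same way, $2\psi(n)a_+(t)\le c_1p_+(t)$ for a set of $t\in(\frac12,\frac34)$ of positive measure. Here $a_+(t)$ is the area of the section of $P$ at height $t$, and $p_+(t)$ is the perimeter above this height.

Choose such $s$ and $t$ outside a null set, and let $X=\Pi\cap\partial^*P\cap\{s<x\cdot n<t\}$. Since $b$ is tangent to the sides of $\Pi$, the divergence theorem gives $\int_Xb\cdot\nu_P=1-a_-(s)-a_+(t)$. With \eqref{eq:cal} we find
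\[
\psi(n)\ge\psi(n)+\kappa\tau\int_X(1-n\cdot\nu_P)\,d\Hd+\frac{c_1}2\big(p_-(s)+p_+(t)\big).
\]
So $\nu_P=n$ a.e.\ on $\Pi\cap\partial^*P$. As $\Pi$ is convex, $1_P$ is a nonincreasing function of $x\cdot n$.
\end{proof}

\subsection{The lower bound for narrow cracks}

\begin{prop}\label{prop:narrow}
Every crack sequence with normal $\nu$ has cost at least $\varphi(\nu)$.
\end{prop}

\begin{proof}
\emph{Step 1. An extremal sequence.} The costs are bounded below by a positive constant. Otherwise Theorem \ref{thm:rig} would give a single rigid motion within $O(\sqrt{\e_k})$ of $y_k$ on fixed portions of both half balls, and \eqref{eq:aff} would give $T_k^+-T_k^-=o(\Delta_k)$.

Suppose that the proposition is false. For $\tau>0$ let $\kappa>0$ be the infimum of $\text{cost}/(\varphi(\nu)+\tau)$ over all crack sequences and all normals. Then $\kappa\le\kappa_0<1$ with $\kappa_0$ independent of $\tau$. We fix $\tau$ so small that
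\begin{equation}\label{eq:less}
\psi:=\kappa(\varphi+\tau|\cdot|)<\varphi\quad\text{on the unit sphere}.
\end{equation}
By definition, $\psi$ satisfies the hypothesis of Lemma \ref{lem:blow}.

A diagonal argument shows that the infimum is attained. So there is a crack sequence with some normal $n$ and $E_{\e_k}(y_k,B)\to\alpha\psi(n)$. We may assume that its energy measures converge in $B$. Zooming to any ball centred on $n^\perp$ gives another crack sequence, so the limit measure is at least $\psi(n)\Hd\res n^\perp$. Its total mass forces equality. Take $\Pi$ and $\delta_0$ from Lemma \ref{lem:flat} and fix $\rho_0$ with $\rho_0\Pi\css B$. Then
\[
e_k:=\rho_0^{1-d}E_{\e_k}(y_k,\rho_0\Pi)\to\psi(n).
\]

\emph{Step 2. Chains of boxes.} Choose $t_k$ with $t_k/\sqrt{\e_k}\to\infty$, $t_k/\Delta_k\to0$ and $|B^\pm\cap\{|y_k-T_k^\pm|>t_k\}|\to0$. Put $\rho_l=2^{-l}\rho_0$ and $t_{k,l}=2^{-l/2}t_k$. By \eqref{eq:aff} there is $K_0$ such that an affine map which is bounded by $2t$ on a subset of $\Pi$ of measure $\frac12$ is bounded by $K_0t$ on $\Pi$.

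A \emph{chain of length $L$} for $y_k$ consists of boxes $\Pi_l=x_l+\rho_l\Pi$ with $\rho_0\Pi=\Pi_0\supset\dots\supset\Pi_L$, and of rigid motions $S_l^\pm$ with $S_0^\pm=T_k^\pm$, such that for all $l\le L$:
\begin{enumerate}[(a)]
\item $E_{\e_k}(y_k,\Pi_l)\le e_k\rho_l^{d-1}$;
\item $|\{x\in x_l+\rho_l\Pi^\pm:|y_k-S_l^\pm|>t_{k,l}\}|\le\frac12\delta_0\rho_l^d$;
\item $|S_l^\pm-S_{l-1}^\pm|\le K_0t_{k,l-1}$ on $\Pi_{l-1}$, if $l\ge1$.
\end{enumerate}
For large $k$ there is a chain of length $0$. Let $\bar L_k$ be the largest $l$ with $\rho_l\ge\sqrt{\e_k}$, and take a chain of maximal length $L_k\le\bar L_k$. Since $\sum_lt_{k,l}=o(\Delta_k)$, property (c) gives $|S_{L_k}^+-S_{L_k}^-|\ge\Delta_k/2$ on $\Pi_{L_k}$.

Zoom so that $\Pi_{L_k}$ becomes $\Pi$. Denote the resulting deformations and rigid motions by $y_k'$ and $\bar S_k^\pm$, and put
\[
\e_k'=\e_k/\rho_{L_k},\qquad t_k'=t_{k,L_k}/\rho_{L_k},\qquad\Delta_k'=\Delta_k/\rho_{L_k}.
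\]
Then $\e_k'\le\sqrt{\e_k}\to0$, $t_k'/\sqrt{\e_k'}=t_k/\sqrt{\rho_0\e_k}\to\infty$ and $\Delta_k'/t_k'\to\infty$.

\emph{Step 3. The last box contains one flat crack.} Along a subsequence the energy measures of $y_k'$ converge in $\Pi$ to a measure $\mu$, and $\mu(\Pi)\le\psi(n)$ by (a). Apply Proposition \ref{prop:comp} in $\Pi$. We may assume that each sequence $\sup_\Pi|T_j^k-\bar S_k^\pm|/t_k'$ is either bounded or tends to infinity. Let $P^\pm$ be the union of those $P_j$ for which it is bounded. These two sets are disjoint, because $\Delta_k'/t_k'\to\infty$.

On each $P_j$ we have $y_k'-T_j^k=o(t_k')$ in measure. By \eqref{eq:aff}, the part of $\{|y_k'-\bar S_k^\pm|\le t_k'\}$ outside $P^\pm$ therefore has measure tending to zero. So (b) gives $|\Pi^\pm\setminus P^\pm|\le\delta_0/2$, and hence $|P^-\triangle\Pi^-|\le\delta_0$. By Lemma \ref{lem:blow},
\[
\int_{\Pi\cap\partial^*P^-}\psi(\nu)\,d\Hd\le\int_I\psi(\nu)\,d\Hd\le\mu(\Pi)\le\psi(n).
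\]
Lemma \ref{lem:flat} shows that $P^-=\Pi\cap\{x\cdot n<h\}$ with $|h|\le\delta_0$. Equality then holds throughout, so
\begin{equation}\label{eq:mu}
\mu=\psi(n)\,\Hd\res\{x\cdot n=h\}\quad\text{in }\Pi,
\end{equation}
and the partition has no other interface. Consequently $P^-$ and $P^+=\Pi\setminus P^-$ are single fragments. Call their rigid motions $\hat S_k^\pm$. Then
\begin{equation}\label{eq:two}
y_k'-\hat S_k^\pm=o(t_k')\text{ in measure on }P^\pm,\qquad|\hat S_k^\pm-\bar S_k^\pm|\le K_0t_k'\text{ on }\Pi
\end{equation}
for large $k$. The second statement follows from the first, from (b) and from the choice of $K_0$.

\emph{Step 4. Conclusion.} Suppose that $L_k<\bar L_k$ for infinitely many $k$. Divide $q$ into $2^{d-1}$ equal cubes with centres $x'$. The boxes $x'+hb+\frac12\Pi$ are disjoint and lie in $\Pi$, so one of them carries at most the fraction $2^{1-d}$ of the energy. Its upper and lower halves lie in $P^+$ and $P^-$. By \eqref{eq:two}, this box and the motions $\hat S_k^\pm$ prolong the chain for large $k$. This contradicts maximality.

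Thus $L_k=\bar L_k$ for large $k$, and $\Delta_k'\ge\Delta_k/(2\sqrt{\e_k})\to\infty$. By \eqref{eq:mu} and \eqref{eq:two}, Lemma \ref{lem:wide} applies after zooming to a small ball about $hb$. It gives $\psi(n)\ge\varphi(n)$, which contradicts \eqref{eq:less}.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{The compactness and $\Gamma$-convergence results}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Pass to a subsequence along which the lower limit is attained and the energy measures converge in $\Omega$ to some $\mu$. Proposition \ref{prop:comp} gives \eqref{eq:conv}, \eqref{eq:div} and $\mu\ge Q(e(u))\,dx$. Proposition \ref{prop:narrow} and Lemma \ref{lem:blow} give $\mu\ge\varphi(\nu)\Hd\res(J_u\cup I)$. The two measures on the right are mutually singular, so \eqref{eq:liminf} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
The assertions on $\varphi$ are Lemma \ref{lem:norm}.

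\emph{Lower bound.} Let $y_k=\id+\sqrt{\e_k}u_k$ have bounded energy, with $u_k\to u$ in measure. In Theorem \ref{thm:comp}, \eqref{eq:aff} gives $T_j^k-\id=O(\sqrt{\e_k})$ for every fragment of positive measure. By \eqref{eq:div} there is only one such fragment, and the limit in \eqref{eq:conv} differs from $u$ by an infinitesimal rigid motion. So $u\in GSBD^2(\Omega)$, and \eqref{eq:liminf} gives $\liminf_kF_{\e_k}(y_k)\ge F(u)$.

\emph{Upper bound.} The $\Gamma$-upper limit is lower semicontinuous. By (E) it suffices to treat $w\in W^{2,\infty}(\Omega\setminus\Sigma;\R^d)$ with a polyhedral jump set $\Sigma$. Fix $\delta>0$ and $N$. Choose finitely many disjoint compact $(d-1)$-dimensional cubes $\Sigma_l\subset\Sigma$, with normals $\nu_l$, such that $\Sigma$ is flat near each $\Sigma_l$, the two traces of $w$ differ everywhere on $\Sigma_l$, and $\Hd(\Sigma\setminus\bigcup_l\Sigma_l)\le\delta$. Near $\Sigma_l$ the restrictions of $w$ to the two sides have Lipschitz extensions $w^0$ and $w^1$, where $w^1$ belongs to the side into which $\nu_l$ points. With the tiling $(\hat y,\hat\chi)$ of $\Sigma_l$ we define
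\[
y_\e(x)=\hat y(x)+\sqrt\e\,w^{\hat\chi(x)}(x)\ \text{ near }\Sigma_l,\qquad y_\e(x)=x+\sqrt\e\,w(x)\ \text{ elsewhere}.
\]
At the remaining lattice points on $\Sigma$ any value may be used. Then $(y_\e-\id)/\sqrt\e\to w$ in measure. We distinguish three kinds of cells.

There are $O(\e^{1-d})$ cells in the $CN\e$-neighbourhoods of the $\Sigma_l$. In such a cell, each of the two groups of entries of $\dg y_\e$ is a translate of the corresponding group of $\dg\hat y$, up to an error $O(\sqrt\e)$. In mixed cells the groups are at distance at least $c/\sqrt\e$. As $\dg\hat y$ is bounded, Assumptions \ref{ass:inv} and \ref{ass:diss} give $W(\dg y_\e)=W_{S(x)}(\dg\hat y)+o(1)$ uniformly. So \eqref{eq:tile} bounds the energy of these cells.

Next consider the other cells whose convex hull meets $\Sigma$, at a point $p$ say. We have $B_{r_0\e/2}(p)\subset\Omega$. Except for $O(\e^{2-d})$ cells near the $(d-2)$-dimensional faces of the simplices, this ball contains a flat disc of radius $r_0\e/2$ lying in $\Sigma\setminus\bigcup_l\Sigma_l$. These cells therefore contribute at most $C\delta+o(1)$, with $C$ independent of $w$.

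In all remaining cells $\dg y_\e=Z+\sqrt\e(\nabla w(x)Z+O(\e))$. By Taylor's formula they contribute at most $\int_\Omega Q(e(w))+o(1)$. Altogether,
\[
\limsup_{\e\to0}F_\e(y_\e)\le\int_\Omega Q(e(w))\,dx+\sum_l\Big(\frac{m_N(\nu_l)}{N^{d-1}}+\frac CN\Big)\Hd(\Sigma_l)+C\delta .
\]
Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{The boundary value problem}

\begin{proof}[Proof of Corollary \ref{cor:min}]
The infima are bounded, as $y=\id+\sqrt\e g$ shows. Apply Theorem \ref{thm:comp} to an admissible sequence with bounded energy. By \eqref{eq:aff} and \eqref{eq:div}, only one fragment meets $\Omega\setminus\Omega_0$ in positive measure, and its rigid motions may be replaced by $\id$. Then $u=g$ outside $\Omega_0$, and the lower limit of the energies is at least $F(u)$. It remains to show that the upper limit of the infima is at most $F(u)$ for every $u\in GSBD^2(\Omega)$ with $u=g$ outside $\Omega_0$.

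Assume $0\in\Omega_0$ and extend $u-g$ by zero. The functions $u_t=g+(u-g)(\cdot/t)$ satisfy $F(u_t)\to F(u)$ as $t\uparrow1$. So we may suppose that $u=g$ outside $t\Omega_0$ for some $t<1$. Let $t<t_1<t_2<1$ and $V=t_2\Omega_0\setminus t_1\overline{\Omega_0}$.

Take $w_n$ from (E) with $\Hd(\Sigma_n\cap\overline V)\to0$, and carry out the preceding construction with cubes $\Sigma_l$ disjoint from $\overline V$. In $V$ the deformation $z_\e=y_\e-\sqrt\e g$ equals $\id+\sqrt\e(w_n-g)$. By the same estimates, its energy on any compact subset of $V$ is at most
\[
\int_VQ(e(w_n-g))\,dx+C\Hd(\Sigma_n\cap\overline V)+o(1).
\]
A diagonal argument thus gives a recovery sequence $y_\e$ for $u$ such that the energy of $z_\e$ tends to zero on compact subsets of $V$.

Apply Theorem \ref{thm:rig} to $z_\e$ on a smaller shell $V'\css V$ bounded by dilates of $\partial\Omega_0$. Since $(z_\e-\id)/\sqrt\e\to0$ in measure on $V$, \eqref{eq:aff} gives $T-\id=o(\sqrt\e)$. So the sum in \eqref{eq:rig} is $o(\e)$ also with $T=\id$ and $R=\Id$. We now proceed as in Step 1 of Lemma \ref{lem:wide}, with dilates of $\partial\Omega_0$ in place of the planes. That is, we keep $z_\e$ inside one such surface in $V'$ and replace it outside by $\id+\zeta(v-\id)$, where the cut-off function $\zeta$ equals one near that surface and vanishes near and beyond the outer boundary of $V'$. Adding $\sqrt\e g$ gives an admissible deformation $y_\e'$.

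Only $o(\e^{1-d})$ of the cells straddling the surface have been changed. The other changed cells in $V$ have energy at most $C|V|+o(1)$, because $W\le C\dist^2(\cdot,\mathcal R)$. Outside $t_2\Omega_0$ the energy of $y_\e'$ tends to $\int_{\Omega\setminus t_2\Omega_0}Q(e(g))$. By Proposition \ref{prop:comp}, this is at most the lower limit of the energy of $y_\e$ there. Hence
\[
\limsup_{\e\to0}F_\e(y_\e')\le F(u)+C|V| ,
\]
and we let $t_2\downarrow t_1$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AC} R. Alicandro, M. Cicalese. A general integral representation result for continuum limits of discrete energies with superlinear growth. \emph{SIAM J. Math. Anal.} 36 (2004).

\bibitem{AFG} R. Alicandro, M. Focardi, M. S. Gelli. Finite-difference approximation of energies in fracture mechanics. \emph{Ann. Scuola Norm. Sup. Pisa} 29 (2000).

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems.} Oxford University Press, 2000.

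\bibitem{BLO} A. Braides, A. Lew, M. Ortiz. Effective cohesive behavior of layers of interatomic planes. \emph{Arch. Ration. Mech. Anal.} 180 (2006).

\bibitem{BS} J. Braun, B. Schmidt. On the passage from atomistic systems to nonlinear elasticity theory. arXiv:1107.4155.

\bibitem{CCS} F. Cagnetti, A. Chambolle, L. Scardia. Korn and Poincar\'e-Korn inequalities for functions with a small jump set. \emph{Math. Ann.} 383 (2022).

\bibitem{CCF} A. Chambolle, S. Conti, G. Francfort. Korn-Poincar\'e inequalities for functions with a small jump set. \emph{Indiana Univ. Math. J.} 65 (2016).

\bibitem{CCI} A. Chambolle, S. Conti, F. Iurlano. Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy. \emph{J. Math. Pures Appl.} 128 (2019).

\bibitem{CC1} A. Chambolle, V. Crismale. A density result in $GSBD^p$ with applications to the approximation of brittle fracture energies. \emph{Arch. Ration. Mech. Anal.} 232 (2019).

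\bibitem{CC2} A. Chambolle, V. Crismale. Compactness and lower semicontinuity in $GSBD$. \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{CG} S. Conti, A. Garroni. Sharp rigidity estimates for incompatible fields as a consequence of the Bourgain Brezis div-curl result. \emph{C. R. Math.} 359 (2021).

\bibitem{CS} S. Conti, B. Schweizer. Rigidity and Gamma convergence for solid-solid phase transitions with $SO(2)$ invariance. \emph{Comm. Pure Appl. Math.} 59 (2006).

\bibitem{CT} G. Cortesani, R. Toader. A density result in SBV with respect to non-isotropic energies. \emph{Nonlinear Anal.} 38 (1999).

\bibitem{DM} G. Dal Maso. Generalised functions of bounded deformation. \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem{FoM} I. Fonseca, S. M\"uller. Quasi-convex integrands and lower semicontinuity in $L^1$. \emph{SIAM J. Math. Anal.} 23 (1992).

\bibitem{FM} G. Francfort, J.-J. Marigo. Revisiting brittle fracture as an energy minimization problem. \emph{J. Mech. Phys. Solids} 46 (1998).

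\bibitem{F1} M. Friedrich. A derivation of linearized Griffith energies from nonlinear models. \emph{Arch. Ration. Mech. Anal.} 225 (2017).

\bibitem{F2} M. Friedrich. Griffith energies as small strain limit of nonlinear models for nonsimple brittle materials. \emph{Math. Eng.} 2 (2020).

\bibitem{FKZ} M. Friedrich, L. Kreutz, K. Zemas. From atomistic systems to linearized continuum models for elastic materials with voids. \emph{Nonlinearity} 36 (2023).

\bibitem{FPS} M. Friedrich, M. Perugini, F. Solombrino. $\Gamma$-convergence for free-discontinuity problems in linear elasticity: homogenization and relaxation. \emph{Indiana Univ. Math. J.} 72 (2023).

\bibitem{FS1} M. Friedrich, B. Schmidt. An analysis of crystal cleavage in the passage from atomistic models to continuum theory. \emph{Arch. Ration. Mech. Anal.} 217 (2015).

\bibitem{FS2} M. Friedrich, B. Schmidt. On a discrete-to-continuum convergence result for a two dimensional brittle material in the small displacement regime. \emph{Netw. Heterog. Media} 10 (2015).

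\bibitem{FS3} M. Friedrich, B. Schmidt. A quantitative geometric rigidity result in SBD. arXiv:1503.06821.

\bibitem{FJM} G. Friesecke, R. D. James, S. M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{JL} R. L. Jerrard, A. Lorent. On multiwell Liouville theorems in higher dimension. \emph{Adv. Calc. Var.} 6 (2013).

\bibitem{P} A. V. Pogorelov. \emph{Extrinsic Geometry of Convex Surfaces.} American Mathematical Society, 1973.

\bibitem{S} B. Schmidt. On the derivation of linear elasticity from atomistic models. \emph{Netw. Heterog. Media} 4 (2009).

\end{thebibliography}

\end{document}
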